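# K-stability of moduli spaces of rank two and rank three bundles on a general curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge 2$ and every degree, the moduli space of semistable rank 3 bundles with fixed determinant on a general curve is K-stable, and hence Kähler–Einstein. The same holds in rank 2 and even degree for $g\ge3$. In both ranks it suffices that the curve be general of a given gonality. We also identify the K-polystable limits over all bridgeless graph curves. In rank 3 these limits are not toric.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Let $\mathrm{SU}_C(r,d)$ be the moduli space of semistable rank $r$ bundles on $C$ with a fixed determinant of degree $d$. It is a Gorenstein Fano variety of Picard rank one and dimension $(r^2-1)(g-1)$ [DN], and it is smooth when $\gcd(r,d)=1$. Xu and Zhuang ask for a proof that it is K-stable and for a description of its limits in K-moduli [XZ, Problem 9].

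**Previous results.** For $g=r=2$ the moduli space is either $\mathbb P^3$ or a smooth intersection of two quadrics. The latter is K-stable [AGP]. The best general result is due to Keller [Ke], who used toric degenerations to prove that $\mathrm{SU}_C(2,1)$ is K-stable for general $C$. This is the only result on the problem recorded in [XZ]. Recently Wang and Wen [WW] proved, in all ranks, the weaker property that the tangent sheaf is slope stable. I know of no previous K-stability result in rank $r\ge3$, or in rank 2 and even degree.

**Results.** Throughout, $\Gamma$ is a connected trivalent graph of genus $g$ **without bridges**. Multiple edges are allowed, and there are automatically no loops. Let $C_\Gamma\in\overline M_g$ be the stable curve with rational components and dual graph $\Gamma$.

**Theorem A.** *Let $r\in\{2,3\}$, $g\ge2$ and $d\in\mathbb Z$. Exclude the case $g=r=2$ with $d$ even, which gives $\mathbb P^3$. There is a Zariski open subset of $\overline M_g$, containing every $C_\Gamma$, such that $\mathrm{SU}_C(r,d)$ is K-stable for every smooth curve $C$ in it.*

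In §4 we define an explicit projective variety $X_\Gamma$, depending also on $r$ and $d$.

**Theorem B.** *Under the same assumptions, $X_\Gamma$ is a K-polystable Fano variety. It is the limit of $\mathrm{SU}_{C_t}(r,d)$ along every one-parameter smoothing $C_t$ of $C_\Gamma$. Hence the rational map from $\overline M_g$ to K-moduli is regular at $C_\Gamma$. For $r=3$, the variety $X_\Gamma$ has dimension $8g-8$ and $\operatorname{Aut}^0(X_\Gamma)$ is a torus of dimension $6g-6$.*

**Corollary C.** *Under the same assumptions:*

1. *$\mathrm{SU}_C(r,d)$ is K-stable and Kähler–Einstein for a general curve of any given gonality, in particular for a general hyperelliptic curve.*
2. *The Fano manifolds $\mathrm{SU}_C(3,1)$ give an irreducible component of K-moduli birational to $M_g$.*

For rank 2, odd degree and a general curve, this recovers Keller's theorem. The main new cases are rank 3 in every degree and rank 2 in even degree. I do not treat every smooth curve or ranks $r\ge4$, so the full problem of Xu and Zhuang remains open.

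**Method.** Cheltsov and Thompson [CT] find the K-polystable limits of a family of threefolds as follows. They discard the obvious degenerations in favour of those on which a finite symmetry group of the general member survives. They then prove K-polystability by equivariant valuative estimates.

We apply this idea to the group $\mathrm{Jac}(C)[r]$, acting by tensor product. To make the group survive, we let $C$ degenerate to an orbifold curve and require the fibre of the bundle at each node to be the regular representation. The symmetry makes the Futaki character of the limit vanish and gives a sharp estimate on the remaining valuations. It also carries K-polystability back to the nearby fibres.

Degenerations to varieties such as $X_\Gamma$ were constructed by Manon [M1, M2] and Biswas–Hurtubise [BH]. See also [BGM] for odd degree in rank 2. We give a separate construction because we need the group action on the family. In higher rank $X_\Gamma$ degenerates further to toric varieties [M2, Fe]. By Theorem B, these further degenerations are K-unstable when $r=3$, so a non-toric argument is needed.

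## 2. Tools from K-stability

A Fano variety is a projective klt variety with $-K$ ample. For a divisorial valuation $w$ over a Fano variety $X$, let $A_X(w)$ be its log discrepancy. Let $s_1,\dots,s_N$ be a basis of $H^0(X,-mK_X)$ adapted to the filtration by $w$. Put
$$S_m(w)=\frac1{mN}\sum_i w(s_i),\qquad \beta(w)=A_X(w)-\lim_m S_m(w),$$
where $m$ is sufficiently divisible [BJ]. We use the following results.

- **(K1)** Let a torus $T$ act on $X$. Suppose $\beta(w)\ge0$ for all $T$-invariant divisorial $w$, with equality only if $w$ comes from a one-parameter subgroup of $T$. Then $X$ is K-polystable [Fu, Li, LWX, Zh]. A toric Fano variety whose anticanonical polytope has barycentre $0$ is K-polystable [BB].
- **(K2)** Let a finite group $G$ act on $X$, and suppose $X$ is K-semistable but not K-polystable. Then $X$ has a $G$-equivariant non-product special test configuration with K-semistable central fibre [Zh, LX, LWX].
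- **(K3)** K-semistability and K-stability are open conditions in $\mathbb Q$-Gorenstein families of Fano varieties. See [Xu].
- **(K4)** The stack of K-semistable Fano varieties of fixed dimension and volume has affine diagonal and a projective good moduli space. It is $\Theta$-reductive: given a K-semistable family over a DVR $\mathcal O$, a test configuration of its generic fibre with K-semistable central fibre extends to a $\mathbb G_m$-equivariant K-semistable family over $\mathbb A^1_{\mathcal O}$ [ABHX, LXZ, Xu].
- **(K5)** A K-polystable Fano variety has a Kähler–Einstein metric, in the singular sense if the variety is singular [CDS, Ti, LXZ]. It is K-stable if its automorphism group is finite.

Write $\mathcal O=\mathbb C[[t]]$ and $\mathbb K=\mathbb C((t))$.

**Lemma 2.1.** *Let $\mathcal X\to\operatorname{Spec}\mathcal O$ be a $\mathbb Q$-Gorenstein family of Fano varieties with a fibrewise action of a finite group $G$. Suppose that the closed fibre $X_0$ is K-polystable and that $(\operatorname{Lie}\operatorname{Aut}X_0)^G=0$. Then the geometric generic fibre is K-polystable.*

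*Proof.* The geometric generic fibre is K-semistable by (K3). Suppose it is not K-polystable. After a finite base change, the test configuration given by (K2) is defined over $\mathbb K$. By (K4) it extends to a K-semistable family $\mathcal Y\to\mathbb A^1_{\mathcal O}$. The $G$-action extends too, because the automorphism scheme is affine over the base and the missing point has codimension two.

Over $t=0$ we obtain a test configuration of $X_0$ with K-semistable central fibre. Its Futaki invariant is zero, so it is a product $X_0\times\mathbb A^1$. Thus $G$ acts through a family of homomorphisms $\rho_s\colon G\to\operatorname{Aut}X_0$, for $s\in\mathbb A^1$. The character of $\operatorname{Ad}\circ\rho_s$ is constant in $s$, so $\rho_0(G)$ fixes no nonzero vector field.

The $\mathbb G_m$-action on the fibre over $s=t=0$ commutes with $\rho_0(G)$, so it is trivial. The weights on the anticanonical sections of the fibres over $s=0$ are constant along $\operatorname{Spec}\mathcal O$, so they all vanish. The original test configuration is therefore trivial, a contradiction. ∎

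## 3. The line with three marked points

From now on $r\in\{2,3\}$. Let $\mathfrak P$ be the stack of rank $r$ bundles $F$ on $\mathbb P^1$, with trivialized determinant and with complete flags at three fixed points $h=1,2,3$. It is smooth and irreducible.

Let $Q_{h,0},\dots,Q_{h,r-1}$ be the graded pieces of the flag at $h$, starting with the quotient of the fibre. Put $\Theta=\det R\Gamma(F(-1))^{-1}$. For $k\in\mathbb Z$ and $\lambda_h\in\mathbb Z^r/\mathbb Z(1,\dots,1)$, put
$$L(k,\lambda)=\Theta^k\otimes\bigotimes_{h,i}Q_{h,i}^{\lambda_{h,i}}.$$
Its *level* is $k$. Its *labels* $n_{h,j}$, indexed by $j\in\mathbb Z/r$, are
$$n_{h,j}=\lambda_{h,j-1}-\lambda_{h,j}\quad(1\le j<r),\qquad n_{h,0}=k+\lambda_{h,r-1}-\lambda_{h,0}.$$
At each point the labels sum to $k$. The anticanonical bundle has level $2r$, and all its labels equal $2$.

Let $N_g^k(\lambda_1,\dots,\lambda_p)$ be the dimension of the space of $\mathfrak{sl}_r$ conformal blocks of genus $g$ and level $k$. If all labels are nonnegative, then by [Pa, LS]
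$$h^0(\mathfrak P,L(k,\lambda))=N_0^k(\lambda_1,\lambda_2,\lambda_3).$$
If some label is negative, there are no sections. Indeed, each label is the degree of $L(k,\lambda)$ on a covering family of rational curves, obtained by varying one member of the periodic lattice chain defined by the flag.

Put
$$\Lambda=\bigoplus_{k,\lambda}H^0(\mathfrak P,L(k,\lambda)),\qquad J=\{a\in(\mathbb Z/r)^3:a_1+a_2+a_3=0\}.$$
By the level one fusion rules, each $a\in J$ gives a nonzero section $z_a$ of level $1$ with $n_{h,j}=\delta_{j,a_h}$. It is unique up to scale. For $r=3$, let $J_0,J_1,J_2$ be the cosets of $\langle(1,1,1)\rangle$ in $J$, and put $y_i=\prod_{a\in J_i}z_a$. Each $y_i$ has level $3$ and all labels equal to $1$.

A Laurent monomial $z^\nu$ has level $k=\sum_a\nu_a$ and labels $n_{h,j}=\sum_{a_h=j}\nu_a$. Counting the coordinates in which two elements of $J$ agree gives
$$\sum_h n_{h,a_h}-k=\begin{cases}2\nu_a,& r=2,\\ 3\nu_a-\sum_{b\in J_i}\nu_b,& r=3,\ a\in J_i.\end{cases}\tag{3.1}$$
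For $r=2$, the multidegree therefore determines the monomial. For $r=3$, it determines the monomial up to products of ratios $y_i/y_j$. The multidegrees of the $z_a$ thus span a lattice of rank $4$ or $7$ respectively, which is the full rank $3r-2$.

**Lemma 3.1** (Manon [M1, M2]). *After rescaling the $z_a$, we have $\Lambda=\mathbb C[z_a:a\in J]$ for $r=2$, and*
$$\Lambda=\mathbb C[z_a:a\in J]/(y_0+y_1+y_2)\quad\text{for }r=3.$$

*Proof.* The section $z_0$ of $\Theta$ cuts out the reduced irreducible divisor of nontrivial bundles. So $\Lambda/z_0\Lambda$ is a domain. Also, $\Lambda[z_0^{-1}]$ is the Laurent polynomial ring in $z_0$ over the ring of $\mathrm{SL}_r$-invariants of three flags.

For $r=2$, these invariants are freely generated by three brackets. For $r=3$, write each flag as a vector $v_h$ and a covector $\phi_h$ with $\phi_h(v_h)=0$. By the fundamental theorems of invariant theory, the invariants are generated by the six $\phi_h(v_{h'})$ with $h\ne h'$, together with $\det v$ and $\det\phi$. The only relation is $\det v\cdot\det\phi=\det(\phi_h(v_{h'}))$.

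Thus the ring $\Lambda'$ in the statement embeds in $\Lambda$, and $\Lambda'[z_0^{-1}]=\Lambda[z_0^{-1}]$.

For $a\ne0$, the section $z_a$ is not divisible by $z_0$, since the quotient would have a negative label. The multidegrees of these $z_a$ span a lattice of rank $3$ or $7$ respectively. This rank equals the dimension of the domain $\Lambda'/z_0\Lambda'$. The image of that domain in $\Lambda/z_0\Lambda$ therefore has the same dimension, so the map is injective. Hence $z_0\Lambda\cap\Lambda'=z_0\Lambda'$, and so $\Lambda=\Lambda'$. ∎

In particular $\Lambda$ is a normal domain, and each $z_a$ is a prime element.

## 4. The varieties $X_\Gamma$

### 4.1. Definition and symmetries

The graph $\Gamma$ has $2g-2$ vertices and $3g-3$ edges. Write an edge as a pair of half-edges $e=\{h,\bar h\}$. Fix an edge $e_0$. Put $d_{e_0}=d$, and put $d_e=0$ for $e\ne e_0$.

Let $\Lambda_\Gamma=\bigotimes_v\Lambda$, with variables $z_{v,a}$. The three marked points of the factor $v$ are indexed by the half-edges at $v$. Call a Laurent monomial *admissible of degree $m$* if it has level $2rm$ at every vertex and
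$$n_{h,j}=n_{\bar h,j'}\quad\text{whenever } e=\{h,\bar h\}\text{ and } j+j'+d_e\equiv0\pmod r.\tag{4.1}$$
Let $R_m\subset\Lambda_\Gamma$ be the span of the admissible monomials of degree $m$ with nonnegative exponents. Define
$$R=\bigoplus_m R_m,\qquad X_\Gamma=\operatorname{Proj}R.$$
The ring $R$ is the ring of invariants of a diagonalizable group acting on $\Lambda_\Gamma$. It is therefore a finitely generated normal domain.

The *weight* of an admissible monomial of degree $m$ is the vector $x_{h,j}=n_{h,j}-2m$. It lies in the real vector space $W$ defined by $\sum_jx_{h,j}=0$ and the matching conditions (4.1). We have $\dim W=(r-1)(3g-3)$.

By §3, the weights of admissible Laurent monomials of degree $0$ form a lattice $M\subset W$ of full rank. There is a monomial of degree $1$ and weight $0$, so $R_m=\bigoplus_{x\in M}R_{m,x}$. Thus the torus $T=\operatorname{Spec}\mathbb C[M]$ acts on $X_\Gamma$. Define linear forms on $W$ by
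$$\ell_{v,a}(x)=\frac1r\sum_{h\text{ at }v}x_{h,a_h}.$$
By (3.1), these forms determine $x$.

An oriented cycle in $\Gamma$ gives integers $\gamma_h\in\{0,\pm1\}$ with $\gamma_{\bar h}=-\gamma_h$ and with sum zero at each vertex. The substitution $z_{v,a}\mapsto z_{v,a+\gamma|_v}$ preserves the relations and the conditions (4.1). It gives an automorphism of $R$ that shifts the coordinates $(x_{h,j})_j$ cyclically by $\gamma_h$.

Every edge lies on a cycle. We obtain two consequences.

- **(S1)** The only vector of $W$ fixed by all these automorphisms is $0$. Hence the weights of $R_m$, counted with multiplicity, sum to zero.
- **(S2)** For $r=3$, a cycle through $v$ permutes $y_{v,0},y_{v,1},y_{v,2}$ cyclically. This is because $\gamma|_v$ is a permutation of $(1,-1,0)$, which does not lie in $\langle(1,1,1)\rangle$.

### 4.2. Rank two

**Proposition 4.1.** *For $r=2$, $X_\Gamma$ is a K-polystable toric Fano variety. No nonzero $T$-weight of $\operatorname{Lie}\operatorname{Aut}X_\Gamma$ has all its coordinates even.*

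*Proof.* By (3.1), the admissible monomial of degree $m$ and weight $x$ has exponents $m+\ell_{v,a}(x)$. So $X_\Gamma$ is the toric variety of the polytope
$$P=\{x\in W:\ell_{v,a}(x)\ge-1\text{ for all }v,a\}.$$
Each $\ell_{v,a}$ is integral on $M$. It is also primitive: a vector supported on one edge at $v$, with entries $\pm2$, lies in $M$ and gives the value $\pm1$. Thus $P$ is the anticanonical polytope. Its barycentre is $0$ by (S1), so (K1) applies.

The nonzero weights of $\operatorname{Lie}\operatorname{Aut}X_\Gamma$ are the Demazure roots. Each root $x$ lies in the relative interior of a facet of $P$ [Ni], say the facet $\ell_{v,a}=-1$.

Suppose that all coordinates of $x$ are even. Then the four integers $\ell_{v,b}(x)$, for $b\in J$, have the same parity, so they are all odd. They are at least $-1$ and have sum zero. Hence at least two of them equal $-1$. So $x$ lies on two distinct supporting hyperplanes of $P$, a contradiction. ∎

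### 4.3. Rank three

**Proposition 4.2.** *For $r=3$, $X=X_\Gamma$ is a K-polystable Fano variety of dimension $8g-8$, and $\operatorname{Aut}^0(X)=T$.*

*Proof.* **Step 1: the weight spaces.** Put
$$B=\prod_v\mathbb P^1_v,\qquad \mathbb P^1_v=\{y_{v,0}+y_{v,1}+y_{v,2}=0\}\subset\mathbb P^2.$$
The forms $\ell_{v,a}$ sum to zero over each coset $J_i$. For fixed $v$ these are their only linear relations, by §3 and because $\Gamma$ has no loops. Define
$$f_{v,i}(x)=-\min_{a\in J_i}\ell_{v,a}(x)\ge0,\qquad q_v(m,x)=2m-\sum_i f_{v,i}(x).$$
For $a\in J_i$, put $\nu_{v,a}(x)=\ell_{v,a}(x)+f_{v,i}(x)$.

By (3.1), $\ell_{v,a}(x)$ is the exponent of $z_{v,a}$ minus the mean exponent on its coset. Extracting from each monomial the largest possible power of each $y_{v,i}$ gives, for $x\in M$,
$$R_{m,x}=z^{\nu(x)}\cdot H^0\big(B,\ \boxtimes_v\,\mathcal O_{\mathbb P^1}(q_v(m,x))\big).\tag{4.2}$$
The weights of $R_m$ are therefore the points of $M\cap mP$, where
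$$P=\{x\in W:q_v(1,x)\ge0\text{ for all }v\}.$$
This is a polytope with $0$ in its interior.

**Step 2: the boundary divisors.** Let $U\subset X$ be the nonvanishing locus of $\prod_{v,i}y_{v,i}^2\in R_3$. Then $U\cong T\times B^\circ$, where $B^\circ\subset B$ is the complement of the divisors $y_{v,i}=0$. In particular $\dim X=8g-8$.

The complement of $U$ is the union of the subvarieties $D_{v,a}$ defined by the prime ideals $R\cap z_{v,a}\Lambda_\Gamma$. We check that each is a divisor.

Let $a\in J_i$. By Step 1, $\nu_{v,a}$ vanishes on a nonempty open subset of $P$. For a weight $x$ of $R_m$ with $\nu_{v,a}(x)=0$, the image of $R_{m,x}$ modulo $z_{v,a}$ has dimension $\prod_{v'\ne v}(q_{v'}(m,x)+1)$. Summing over such $x$ shows that the Hilbert function of $D_{v,a}$ grows like $m^{\dim X-1}$.

The $z_{v,a}$-adic valuation takes the value $1$ on $y_{v,i}/y_{v,j}$ for $j\neq i$. So its restriction to $\mathbb C(X)$ is $\operatorname{ord}_{D_{v,a}}$. Its restriction to $\mathbb C(B)$ is the order along $y_{v,i}=0$.

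For $x\in M$, the monomial $z^{3\ell(x)}$ is a rational function on $X$ of weight $3x$. Its order along $D_{v,a}$ is $3\ell_{v,a}(x)$. Together these descriptions show that the $D_{v,a}$ are pairwise distinct.

**Step 3: log discrepancies.** Let $w$ be a $T$-invariant divisorial valuation, and let $u$ be its restriction to $\mathbb C(B)$. Then $u$ is divisorial or trivial. In the trivial case put $A_B(u)=0$.

For a rational top form $\Omega$, write $\alpha(\Omega,c\operatorname{ord}_E)=c(1+\operatorname{ord}_E\Omega)$, with value $0$ at the trivial valuation. Let $\Omega_T$ be an invariant volume form on $T$. Put
$$\Omega_B=\bigwedge_v d\log(y_{v,0}/y_{v,1}),\qquad \Omega=\Omega_T\wedge\Omega_B,\qquad s_0=\prod_v y_{v,0}y_{v,1}.$$
We regard $s_0$ both as an element of $R_{1,0}$ and as a section of $-K_B$.

Since $w$ is $T$-invariant, its value on an element of $\mathbb C(B)[M]$ is the minimum of its values on the homogeneous terms. So $w$ is monomial in the torus coordinates and a uniformizer of $u$. As $\Omega_T$ is logarithmic,
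$$\alpha(\Omega,w)=\alpha(\Omega_B,u)=A_B(u)-u(s_0).$$

The form $\Omega$ has no zeros or poles on $U$. Applying the last formula to each $D_{v,a}$ gives $\operatorname{div}\Omega=-\operatorname{div}s_0$ on $X$. Hence $-K_X$ is $\mathbb Q$-Cartier and ample, and $R_m=H^0(X,-mK_X)$ for sufficiently divisible $m$. Moreover,
$$A_X(w)-w(s_0)=A_B(u)-u(s_0).\tag{4.3}$$

Let $\xi(x)=\frac13w(z^{3\ell(x)})$. This is a linear function of $x$. For a nonzero section $s=z^{\nu(x)}p$ as in (4.2), define an effective $\mathbb Q$-divisor on $B$ by
$$\Phi_s=\operatorname{div}p+\sum_{v,i}f_{v,i}(x)\,\{y_{v,i}=0\}.$$
We have $s^3=z^{3\ell(x)}\,p^3\prod_{v,i} y_{v,i}^{3f_{v,i}(x)}$. Divide by $s_0^{3m}$, apply $w$, and use (4.3). This gives
$$w(s)-mA_X(w)=\xi(x)+u(\Phi_s)-mA_B(u).\tag{4.4}$$

If $u$ is nontrivial, a general $s\in R_{m,0}$ gives $A_X(w)\ge A_B(u)>0$. If $u$ is trivial, then $\xi\ne0$, and a weight $x$ with $\xi(x)<0$ gives $A_X(w)>0$. Since $X$ has a $T$-equivariant log resolution, $X$ is klt.

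**Step 4: the main estimate.** We claim that there is a constant $c>0$ such that every $T$-invariant divisorial $w$ satisfies
$$\beta(w)\ \ge\ \frac c2\,A_B(u).\tag{4.5}$$

Put $N=\dim R_m$ and
$$c_v(m)=\frac1{mN}\sum_x f_{v,i}(x)\dim R_{m,x}.$$
By (S2), this number does not depend on $i$. So the average of $q_v(m,x)/m$ over a basis of weight vectors is $2-3c_v(m)$. By (4.2),
$$\lim_m c_v(m)=\frac{\int_P f_{v,i}(x)\prod_{v'}q_{v'}(1,x)\,dx}{\int_P\prod_{v'}q_{v'}(1,x)\,dx}>0.$$
Let $c(m)=\min_v c_v(m)$ and $c=\lim_m c(m)$.

Choose a closed point $b$ in the closure of the centre of $u$ on $B$. Choose affine coordinates $t_v$ on the $\mathbb P^1_v$ that vanish at $b$. The space of sections on $B$ in (4.2) becomes the space of polynomials of degree at most $q_v(m,x)$ in each $t_v$. Fix $m$, and give the $t_v$ positive integer orders so that the finitely many monomials that occur have distinct orders.

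Any two filtrations of a finite-dimensional vector space have a common adapted basis; we use this as in [AZ]. In each $R_{m,x}$, choose a basis adapted both to $u$ and to the weighted order of vanishing at $b$. The initial monomials of this basis are all the monomials of the space, each occurring once. Their average exponent of $t_v$ is $q_v(m,x)/2$.

By (4.4) and $T$-invariance, the union $s_1,\dots,s_N$ of these bases is adapted to $w$. Put $\Phi=\frac1{mN}\sum_j\Phi_{s_j}$. Sum (4.4) over the basis. The terms $\xi(x)$ cancel by (S1), leaving
$$S_m(w)-A_X(w)=u(\Phi)-A_B(u).\tag{4.6}$$

For each $v$, at most one of the three divisors $y_{v,i}=0$ passes through $b$. After clearing denominators, a local equation of $\Phi$ has a monomial initial term. Its normalized exponent of $t_v$ is at most
$$c_v(m)+\frac{2-3c_v(m)}2=1-\frac{c_v(m)}2\le1-\frac{c(m)}2 .$$
By semicontinuity, the log canonical threshold of a function at $b$ is at least that of its weighted initial term. So the pair $\big(B,(1-c(m)/2)^{-1}\Phi\big)$ is log canonical near $b$. Therefore
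$$u(\Phi)\le\Big(1-\frac{c(m)}2\Big)A_B(u).$$
Substituting in (4.6) and letting $m\to\infty$ proves (4.5).

Thus $\beta(w)\ge0$, and equality forces $u$ to be trivial. In that case $w$ comes from a one-parameter subgroup of $T$. By (K1), $X$ is K-polystable.

**Step 5: automorphisms.** We first show that $h^0(X,\mathcal O_X(D_{v,a}))=1$. Let $\varphi$ be a rational function of weight $x$ with $\operatorname{div}\varphi+D_{v,a}\ge0$. By Step 2, $\varphi z_{v,a}$ lies in $\Lambda_\Gamma$.

This element has level $0$ at every vertex other than $v$, so all its labels at those vertices vanish. Every edge has an end different from $v$, hence $x=0$. So $\varphi z_{v,a}$ has the same multidegree as $z_{v,a}$, and $\varphi$ is constant.

The connected linear group $\operatorname{Aut}^0(X)$ acts trivially on the class group. It therefore preserves each $D_{v,a}$, and hence preserves $U$. By Rosenlicht's theorem it rescales each unit on $U$. The relation $y_{v,0}/y_{v,2}+y_{v,1}/y_{v,2}=-1$ forces it to fix both ratios. So it acts trivially on $B^\circ$ and rescales the torus coordinates. Hence $\operatorname{Aut}^0(X)=T$. ∎

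## 5. An equivariant degeneration

**Lemma 5.1.** *For a smooth curve $C$ of genus $g$ and every $m\ge0$, we have $h^0(\mathrm{SU}_C(r,d),-mK)=\dim R_m$.*

*Proof.* Put $k=2rm$. Index the fundamental weights $\varpi_j$ by $\mathbb Z/r$, with $\varpi_0=0$. By [BL, §§8–9], the left side is $N_g^k(k\varpi_{-d})$. The sign of $d$ is immaterial, by duality.

Apply the factorization rule [TUY] to $\Gamma$, with the marked point placed on an extra vertex subdividing $e_0$. The result is a sum, over all assignments of level $k$ weights $\lambda_h$ to the half-edges of $\Gamma$, of products of three-point dimensions.

On an edge $e\ne e_0$, the two weights must be dual. Duality negates the index of a label, so this is condition (4.1).

The edge $e_0=\{h,\bar h\}$ contributes the factor $N_0^k(\lambda_h^*,\lambda_{\bar h}^*,k\varpi_{-d})$. By Lemma 3.1, only the variables $z_a$ with $a_3=-d$ contribute to it. So this factor is $1$ if (4.1) holds and $0$ otherwise. The resulting sum is $\dim R_m$. ∎

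**Proposition 5.2.** *Consider a stable curve over $\mathcal O$ with smooth generic fibre $C_{\mathbb K}$ and closed fibre $C_\Gamma$. After a finite base change, there is a $\mathbb Q$-Gorenstein family $\mathcal X\to\operatorname{Spec}\mathcal O$ with generic fibre $\mathrm{SU}_{C_{\mathbb K}}(r,d)$ and closed fibre $X_\Gamma$. A finite group $G$ acts fibrewise on $\mathcal X$, and $(\operatorname{Lie}\operatorname{Aut}X_\Gamma)^G=0$.*

*Proof.* **Step 1: the twisted curve.** After a base change, the thickness of each node is divisible by $r$. The family is then the coarse space of a twisted curve $\mathcal C\to\operatorname{Spec}\mathcal O$ [AV, Ol]. It is unchanged away from the nodes. At a node it is étale locally
$$\big[\operatorname{Spec}\big(\mathcal O[\sigma,\tau]/(\sigma\tau-t^l)\big)\big/\mu_r\big],\qquad \zeta\cdot(\sigma,\tau)=(\zeta\sigma,\zeta^{-1}\tau).$$
Each component $\mathcal P_v$ of the closed fibre $\mathcal C_0$ has a coarse map $\pi\colon\mathcal P_v\to\mathbb P^1$ and three stacky points $p_h$ of degree $1/r$.

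Call a rank $r$ bundle *regular* if its fibre at each node is the regular representation of $\mu_r$. Choose integers $b_h$ with $b_h+b_{\bar h}+r-1=d_e$. For a regular bundle $E$ on $\mathcal C_0$, put
$$F_v=\pi_*\Big(E|_{\mathcal P_v}\big(-\textstyle\sum_{h\text{ at }v} b_hp_h\big)\Big).$$
The order of vanishing at $p_h$ defines a complete flag in the corresponding fibre of $F_v$. This is the standard equivalence between bundles on root stacks and parabolic bundles [Bo].

Up to tensoring by a fixed line, $Q_{h,i}$ is the eigenline of $E$ at the node whose invariant sections vanish to order $b_h+i$. The two branches have inverse characters. Hence $Q_{h,i}$ and $Q_{\bar h,i'}$ give the same eigenline exactly when $(b_h+i)+(b_{\bar h}+i')\equiv0$, that is, when
$$i+i'+1+d_e\equiv0\pmod r.\tag{5.1}$$

We also have
$$\det E|_{\mathcal P_v}=\pi^*\det F_v\otimes\mathcal O_{\mathcal P_v}\big(\textstyle\sum_h \kappa_hp_h\big),\qquad \kappa_h=rb_h+\tfrac{r(r-1)}2.$$
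Since $\kappa_h+\kappa_{\bar h}=rd_e$, the line bundles $\mathcal O_{\mathcal P_v}(\sum\kappa_hp_h)$ glue to a line bundle of degree $\sum_e d_e=d$ on $\mathcal C_0$. Its deformations are unobstructed, so Grothendieck's existence theorem lifts it to a line bundle $\mathcal L$ on $\mathcal C$.

Let $\mathfrak B\to\operatorname{Spec}\mathcal O$ be the stack of regular rank $r$ bundles $E$ with an isomorphism $\det E\cong\mathcal L$. It is algebraic. It is smooth over $\mathcal O$, because coherent $H^2$ vanishes on twisted curves. Its generic fibre is the usual irreducible stack of bundles with determinant $\mathcal L_{\mathbb K}$. Let $\omega$ be its relative canonical bundle.

**Step 2: the closed fibre.** A point of $\mathfrak B_0$ consists of a point of $\prod_v\mathfrak P$ together with gluing data. At each edge, the gluing data are isomorphisms $Q_{h,i}\cong Q_{\bar h,i'}$ for the pairs (5.1), with prescribed product.

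Thus $\mathfrak B_0\to\prod_v\mathfrak P$ is a torsor under $\mathbb T=\prod_eT_r$, where $T_r\subset\mathrm{SL}_r$ is the diagonal torus. In particular $\mathfrak B_0$ is irreducible, and its canonical bundle is pulled back from $\prod_v\mathfrak P$.

A character of $\mathbb T$ is a collection $\chi_h\in\mathbb Z^r/\mathbb Z(1,\dots,1)$ with $\chi_{\bar h,i'}=-\chi_{h,i}$ for the pairs (5.1). The corresponding summand of $H^0(\mathfrak B_0,\omega^{-m})$ is the space of sections of a line bundle on $\prod_v\mathfrak P$. This line bundle has level $2rm$ at each vertex and labels
$$n_{h,j}=2m+\chi_{h,j-1}-\chi_{h,j}.$$
As $\chi$ varies, these run exactly once through the labelings of level $2rm$ that satisfy (4.1). We obtain an isomorphism of graded rings
$$\bigoplus_mH^0(\mathfrak B_0,\omega^{-m})\cong R.$$
The torus $\mathbb T$ acts through an isogeny onto $T$, given on weights by $x_{h,j}=\chi_{h,j-1}-\chi_{h,j}$.

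**Step 3: the family.** Put $\mathcal R_m=H^0(\mathfrak B,\omega^{-m})$. By [BL, §§8–9],
$$H^0(\mathfrak B_{\mathbb K},\omega^{-m})=H^0(\mathrm{SU}_{C_{\mathbb K}}(r,d),-mK).$$
The order of vanishing along the prime divisor $\mathfrak B_0$ defines a norm on this finite-dimensional $\mathbb K$-vector space. Its unit ball is $\mathcal R_m$. Since $\mathbb K$ is complete, $\mathcal R_m$ is a lattice.

Restriction gives an injection $\mathcal R_m/t\mathcal R_m\hookrightarrow R_m$. It is bijective by Lemma 5.1. By Nakayama's lemma in each degree, $\mathcal R=\bigoplus_m\mathcal R_m$ is finitely generated. Hence $\mathcal X=\operatorname{Proj}\mathcal R$ is a flat projective family with the required fibres.

The fibres are normal, so $\mathcal X$ is normal. Let $H$ be the ample $\mathbb Q$-Cartier class defined by the grading. Then $K_{\mathcal X/\mathcal O}+H$ is $\mathbb Q$-linearly trivial on the generic fibre. The closed fibre is a principal prime divisor, so $K_{\mathcal X/\mathcal O}\sim_{\mathbb Q}-H$. By §4, $\mathcal X$ is therefore a $\mathbb Q$-Gorenstein family of Fano varieties.

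**Step 4: the group.** Let $G=H^1(\mathcal C,\mu_r)$, the group of line bundles with a trivialization of their $r$-th power. Such objects lift uniquely from the closed fibre, so $G=H^1(\mathcal C_0,\mu_r)$ is finite.

The regular representation is unchanged by tensoring with a character. So tensor product by an element of $G$ is an automorphism of $\mathfrak B$ over $\mathcal O$. By functoriality of $\omega$, the group $G$ acts on $\mathcal R$ and on $\mathcal X$. We use two kinds of elements.

(a) Glue the trivial line bundles on the $\mathcal P_v$ by $\zeta\in\mu_r$ at an edge $e$, and by $1$ at all other edges. This element acts on $\mathfrak B_0$ as the scalar $\zeta$ in the factor $T_r$ at $e$.

(b) Let $\gamma$ be an oriented cycle. The line bundles $\mathcal O_{\mathcal P_v}(\sum\gamma_hp_h)$ have trivial $r$-th powers and matching characters at the nodes. They glue to an element of $G$. Tensoring by it permutes the eigenlines cyclically at each node of the cycle. So it normalizes $\mathbb T$, and it acts on each corresponding factor $T_r$ by an $r$-cycle.

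An $r$-cycle fixes no nonzero vector of $\operatorname{Lie}T_r$, and every edge lies on a cycle. So the elements (b) have no common nonzero fixed vector in $\operatorname{Lie}T$. For $r=3$ this finishes the proof, by Proposition 4.2.

For $r=2$, the element (a) at $e=\{h,\bar h\}$ with $\zeta=-1$ acts in weight $x$ by $(-1)^{x_{h,0}}$. So a $G$-invariant vector field involves only weights whose coordinates are all even. By Proposition 4.1 it lies in $\operatorname{Lie}T$, and hence it is zero. ∎

## 6. Proofs of the main results

Outside the excluded case, $\mathrm{SU}_C(r,d)$ has a finite automorphism group. For $g\ge3$ this is proved in [KP], and for coprime rank and degree in [NR].

The remaining case is $g=2$, $r=3$ and $3\mid d$. There the ample generator of the Picard group defines a double cover of $\mathbb P^8$, branched along the dual of the Coble cubic [Or]. The singular locus of that cubic is a linearly nondegenerate abelian surface. A connected group of projective transformations preserving such a surface is trivial, so finiteness holds here too.

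**Proof of Theorem A.** Choose an étale cover of the moduli stack of smooth curves over which the universal curve has a line bundle of degree $d$. Over this cover, the spaces $\mathrm{SU}_C(r,d)$ form a flat family of Gorenstein Fano varieties. By (K3), the locus $Z\subset M_g$ where they are not K-stable is closed.

Suppose that some $C_\Gamma$ lies in the closure $\overline Z\subset\overline M_g$. Then there is a stable curve over $\mathcal O$ with closed fibre $C_\Gamma$ whose generic point maps into $Z$. Apply Proposition 5.2 to it.

The closed fibre $X_\Gamma$ is K-polystable by Propositions 4.1 and 4.2. By Lemma 2.1, the geometric generic fibre is K-polystable. Its automorphism group is finite, so it is K-stable. This contradicts the definition of $Z$. Thus $\overline M_g\setminus\overline Z$ is the required open set. ∎

**Proof of Theorem B.** Everything except the regularity of the rational map is contained in Propositions 4.1, 4.2 and 5.2.

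The K-moduli space is projective, and every smoothing of $C_\Gamma$ has the same limit $X_\Gamma$ in it. So the closure of the graph of the rational map has exactly one point over $C_\Gamma$. Since $\overline M_g$ is normal, Zariski's main theorem shows that the map is regular there. ∎

**Proof of Corollary C.** (1) Take two copies of a maximally degenerate stable rational curve with $g+1$ marked points, and glue corresponding points. The dual graph $\Gamma$ is trivalent of genus $g$ and has no bridges.

Now take one copy, and attach at each marked point a rational tail carrying two branch points. The admissible double cover of this curve has stable model $C_\Gamma$. Hence $C_\Gamma$ is a limit of smooth hyperelliptic curves, and the open set of Theorem A meets the hyperelliptic locus.

For each $k\ge2$, the locus of curves of gonality at most $k$ is irreducible and contains the hyperelliptic locus. Its general member therefore lies in that open set. Now apply (K5).

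(2) By [NR], the manifold $\mathrm{SU}_C(3,1)$ determines $C$, and its deformation space is smooth of dimension $3g-3$. So a dense open subset of $M_g$ maps injectively to K-moduli, and its image is dense in an irreducible component. In characteristic zero, an injective dominant map of varieties is birational. ∎

## References

- [ABHX] J. Alper, H. Blum, D. Halpern-Leistner, C. Xu, *Reductivity of the automorphism group of K-polystable Fano varieties*, Invent. Math. 222 (2020).
- [AGP] C. Arezzo, A. Ghigi, G. P. Pirola, *Symmetries, quotients and Kähler–Einstein metrics*, J. reine angew. Math. 591 (2006).
- [AV] D. Abramovich, A. Vistoli, *Compactifying the space of stable maps*, J. Amer. Math. Soc. 15 (2002).
- [AZ] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).
- [BB] R. Berman, B. Berndtsson, *Real Monge–Ampère equations and Kähler–Ricci solitons on toric log Fano varieties*, Ann. Fac. Sci. Toulouse 22 (2013).
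- [BGM] P. Belmans, S. Galkin, S. Mukhopadhyay, *Graph potentials and symplectic geometry of moduli spaces of vector bundles*, arXiv:2206.11584.
- [BH] I. Biswas, J. Hurtubise, *Degenerations of bundle moduli*, arXiv:2109.13358.
- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).
- [BL] A. Beauville, Y. Laszlo, *Conformal blocks and generalized theta functions*, Comm. Math. Phys. 164 (1994).
- [Bo] N. Borne, *Fibrés paraboliques et champ des racines*, Int. Math. Res. Not. (2007).
- [CDS] X. Chen, S. Donaldson, S. Sun, *Kähler–Einstein metrics on Fano manifolds I–III*, J. Amer. Math. Soc. 28 (2015).
- [CT] I. Cheltsov, A. Thompson, *K-moduli of Fano threefolds in family №3.10*, arXiv preprint (2023).
- [DN] J.-M. Drézet, M. S. Narasimhan, *Groupe de Picard des variétés de modules de fibrés semi-stables sur les courbes algébriques*, Invent. Math. 97 (1989).
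- [Fe] J. Fei, *Three-point conformal blocks in type A via theta bases and Laurent phenomenon algebras*, arXiv:2612.05264.
- [Fu] K. Fujita, *A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties*, J. reine angew. Math. 751 (2019).
- [Ke] J. Keller, work on K-stability of moduli of rank two bundles (2024), Theorem 1.1, as quoted in [WW, §1] and [XZ].
- [KP] A. Kouvidakis, T. Pantev, *The automorphism group of the moduli space of semistable vector bundles*, Math. Ann. 302 (1995).
- [Li] C. Li, *K-semistability is equivariant volume minimization*, Duke Math. J. 166 (2017).
- [LS] Y. Laszlo, C. Sorger, *The line bundles on the moduli of parabolic G-bundles over curves and their sections*, Ann. Sci. École Norm. Sup. 30 (1997).
- [LWX] C. Li, X. Wang, C. Xu, *Algebraicity of the metric tangent cones and equivariant K-stability*, J. Amer. Math. Soc. 34 (2021).
- [LX] C. Li, C. Xu, *Special test configuration and K-stability of Fano varieties*, Ann. of Math. 180 (2014).
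- [LXZ] Y. Liu, C. Xu, Z. Zhuang, *Finite generation for valuations computing stability thresholds and applications to K-stability*, Ann. of Math. 196 (2022).
- [M1] C. Manon, *The algebra of conformal blocks*, arXiv:0910.0577.
- [M2] C. Manon, *The algebra of $SL_3(\mathbb C)$ conformal blocks*, arXiv:1206.2535.
- [Ni] B. Nill, *Complete toric varieties with reductive automorphism group*, Math. Z. 252 (2006).
- [NR] M. S. Narasimhan, S. Ramanan, *Deformations of the moduli space of vector bundles over an algebraic curve*, Ann. of Math. 101 (1975).
- [Ol] M. Olsson, *(Log) twisted curves*, Compos. Math. 143 (2007).
- [Or] A. Ortega, *On the moduli space of rank 3 vector bundles on a genus 2 curve and the Coble cubic*, J. Algebraic Geom. 14 (2005).
- [Pa] C. Pauly, *Espaces de modules de fibrés paraboliques et blocs conformes*, Duke Math. J. 84 (1996).
- [Ti] G. Tian, *K-stability and Kähler–Einstein metrics*, Comm. Pure Appl. Math. 68 (2015).
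- [TUY] A. Tsuchiya, K. Ueno, Y. Yamada, *Conformal field theory on universal family of stable curves with gauge symmetries*, Adv. Stud. Pure Math. 19 (1989).
- [WW] J. Wang, X. Wen, *Stability of representation cohomology sheaves on moduli spaces of bundles*, arXiv:2610.01481.
- [Xu] C. Xu, *K-stability of Fano Varieties*, Cambridge University Press (2025).
- [XZ] C. Xu, Z. Zhuang, *Open problems in K-stability of Fano varieties*, arXiv:2601.15576.
- [Zh] Z. Zhuang, *Equivariant K-stability and optimal destabilization*, Invent. Math. 226 (2021).
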